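\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title[A one-sided bound for lattice points in ovals]{A one-sided bound for lattice points in ovals and the reach of the resonance method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11P21; Secondary 11L03, 11L07}

\begin{document}

\begin{abstract}
Dirichlet's approximation theorem and the resonance method produce large negative values of the lattice point remainder of an oval, but no large positive ones. We show that large positive values need not exist. Arbitrarily close to any smooth oval, the disc included, there is a smooth oval whose remainder is at most $CR^{1/2}$ for every dilation $R\geq2$. Thus Krupi\v cka's $\Omega_+$-theorem of 1957 is best possible. We also prove, for every oval, that the absence of large positive values forces exceptionally large negative ones. In Gauss' circle problem it follows that the conjectured upper bound for $|P(x)|$ implies $P(x)=\Omega_+(x^{1/4}(\log x)^{1/4-\varepsilon})$.
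\end{abstract}
\maketitle

\section{Introduction and main results}

By an \emph{oval} we mean a compact convex set $\B\subset\R^2$ with the origin in its interior, whose boundary is $C^\infty$ and has positive curvature. Write its support function as $H(\xi):=\max_{x\in\B}x\cdot\xi=|\xi|h(\theta_\xi)$, where $\theta_\xi$ is the argument of $\xi$. Then $\rho:=h+h''$ is the radius of curvature. To $\B$ we attach the trigonometric series with positive coefficients
\begin{equation}\label{eq:F}
F(u):=\Re\Big(e^{\pi i/4}\sum_{\xi\in\Z^2\setminus\{0\}}a(\xi)\,\e(uH(\xi))\Big),\qquad a(\xi):=\frac{\rho(\theta_\xi)^{1/2}}{\pi|\xi|^{3/2}},\quad\e(x):=e^{2\pi ix}.
\end{equation}
It governs the lattice point remainder through the formula
\[
E(R):=\#(R\B\cap\Z^2)-\operatorname{area}(\B)R^2=-R^{1/2}F(R)+O(R^{-1/2}).
\]
Krupi\v cka \cite{Kr} in 1957 and Nowak \cite{No} in 1985 proved, respectively, that every oval satisfies
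\begin{equation}\label{eq:known}
E(R)=\Omega_+\big(R^{1/2}\big)\quad\text{and}\quad E(R)=\Omega_-\big(R^{1/2}(\log R)^{1/4}\big).
\end{equation}

Here $f=\Omega_+(g)$ stands for $\limsup f/g>0$ and $f=\Omega_-(g)$ for $\liminf f/g<0$. Implied constants may depend on the oval and on fixed parameters such as $\varepsilon$. The set of ovals carries the $C^\infty$-topology of the functions $h$.

For the disc, where one writes $P(x):=E(\sqrt x)$, both parts of \eqref{eq:known} are due to Hardy \cite{Ha}. The second part was refined by Hafner \cite{Hf} and, without control of the sign, by Soundararajan \cite{So}. Sourmelidis \cite{Sr} and Mahatab \cite{Ma} then replaced Dirichlet's approximation theorem by the resonance method. With this method Lamzouri \cite{La2} reached
\begin{equation}\label{eq:Lam}
P(x)=\Omega_-\big((x\log x)^{1/4}(\log\log x)^{(3/4)(2^{1/3}-1)}\big),
\end{equation}
which is conjectured to be the maximal order of $|P(x)|$; see \cite{So,La1}.

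Much less is known about the other sign. Hardy stated that $P(x)=\Omega_+((x\log x)^{1/4})$, but gave no proof (see \cite[\S1.2]{IKKN}). Following Ingham \cite{In}, Corr\'adi and K\'atai \cite{CK} used the linear independence of square roots to obtain
\[
P(x)=\Omega_+\big(x^{1/4}\exp\big(c(\log\log x)^{1/4}(\log\log\log x)^{-3/4}\big)\big).
\]
For general ovals we know of no improvement on the first part of \eqref{eq:known}. In dimension at least four, by contrast, a power of the logarithm is known in both directions \cite[\S3.2]{IKKN}. One may therefore suspect that the asymmetry in the plane is a defect of the methods. Our main result shows that it is not.

\begin{thm}\label{thm:main}
Let $\varepsilon>0$. Every neighbourhood of every oval contains an oval $\B$ such that, for some $C>0$ and all $R\geq2$,
\[
-CR^{1/2}(\log R)^{1/2+\varepsilon}\leq E(R)\leq CR^{1/2}.
\]
Moreover, all the frequencies $H(\xi)$, $\xi\in\Z^2$, of $\B$ are rational.
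\end{thm}

For these ovals the maximal order of $E(R)$ in the positive direction is exactly $R^{1/2}$. For comparison, Huxley's bound \cite{Hu} for an arbitrary oval is $E(R)\ll R^{131/208+\varepsilon}$. Theorem \ref{thm:main} also shows that no argument valid for all ovals near the disc can give even $\limsup P(x)x^{-1/4}=\infty$. This includes any form of the resonance method that uses only the positivity and the size of the coefficients in \eqref{eq:F}.

The exponent of the logarithm in Theorem \ref{thm:main} is larger than the $1/4$ in \eqref{eq:known}. Some increase is unavoidable. Set
\[
M_\pm(X):=\max\Big(1,\ \sup_{1\leq R\leq X}\frac{\pm E(R)}{R^{1/2}}\Big).
\]

\begin{thm}\label{thm:trade}
For every oval, every $\varepsilon>0$ and all $X\geq2$,
\[
M_+(X)^2M_-(X)^3\gg(\log X)^{5/4-\varepsilon}.
\]
\end{thm}

The exponents balance when both factors have size $(\log X)^{1/4}$. This has the following consequence for the circle.

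\begin{cor}\label{cor:circle}
Let $0<\alpha<5/12$. If $P(x)\geq-x^{1/4}(\log x)^{\alpha}$ for all large $x$, then for every $\varepsilon>0$
\[
P(x)=\Omega_+\big(x^{1/4}(\log x)^{5/8-3\alpha/2-\varepsilon}\big).
\]
In particular, if \eqref{eq:Lam} is the maximal order of $|P(x)|$ up to a factor $(\log x)^{o(1)}$, then $P(x)=\Omega_+(x^{1/4}(\log x)^{1/4-\varepsilon})$.
\end{cor}

\begin{rem}
We do not improve the theorem of Corr\'adi and K\'atai unconditionally. We also leave open the least possible growth of $M_-$ when $M_+$ is bounded. The two theorems place its exponent between $5/12$ and $1/2$.
\end{rem}

The idea behind Theorem \ref{thm:main} is as follows. Near $u=0$ all terms of \eqref{eq:F} resonate, and $F(u)$ resembles a multiple of
\[
\int_0^\infty\lambda^{-1/2}\cos(2\pi u\lambda+\pi/4)\dd\lambda=\begin{cases}0,&u>0,\\ |2u|^{-1/2},&u<0.\end{cases}
\]
Dirichlet's theorem forces this peak to recur. We make the frequencies rational, with denominators $q_1\mid q_2\mid\cdots$ so small that all large values come from recurrences. If the frequencies resonating at $u=q_J$ were exactly those below some threshold, the truncated peak would overshoot in both directions. We therefore assign the denominators at random, so that the proportion of resonating frequencies is a positive definite function of the frequency. The truncated peak is then non-negative.

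Two difficulties remain. The frequencies that do not resonate must cancel at every dilation. We arrange this by smooth random perturbations, which we analyse with the broad--narrow decomposition of Bourgain and Guth \cite{BG} and a count in the spirit of Prony's method. Also, the values of $F$ at negative $u$ recur as well, and there $F$ has logarithmic singularities. These turn out to have the favourable sign. The proof of Theorem \ref{thm:trade} uses the Gamma density as a kernel, an idea we take from Lamzouri \cite{La2}, although with a different range of the parameter.

Both theorems are proved in Section \ref{sec:proofs}. Section \ref{sec:app} contains the applications, and Section \ref{sec:Kron} compares our ovals with generic ones.

\section{Proofs of the main results}\label{sec:proofs}

We fix two even smooth functions $\psi,\Lambda:\R\to[0,1]$, both non-increasing on $[0,\infty)$. The function $\psi$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The function $\Lambda$ is supported in $[-1,1]$, has $\Lambda(0)=1$ and has a non-negative Fourier transform; a normalized self-convolution of $\psi(4\lambda)$ will do. For $\lambda\geq0$ we put
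\[
\beta(\lambda):=\psi(\lambda)-\psi(2\lambda),\qquad w(\lambda):=\Lambda(\lambda)-\Lambda(2\lambda).
\]
Thus $\beta\geq0$ is supported in $[1/2,2]$, and $0\leq w(\lambda)\ll\lambda^2$. The letter $\eta$ denotes a small positive constant, which we decrease finitely many times without renaming it.

\subsection{Preliminaries}
We regard $F$ as a tempered distribution on $\R$. For $\zeta$ bounded away from $0$, stationary phase (see \cite{He} and \cite[\S7.7]{Ho}) gives
\[
\int_\B\e(x\cdot\zeta)\dd x=b(\zeta)\e(H(\zeta))+\overline{b(-\zeta)}\e(-H(-\zeta)),\qquad b=-\tfrac12e^{\pi i/4}a+b_1,
\]
with $b_1(\zeta)\ll|\zeta|^{-5/2}$ and $\nabla b_1(\zeta)\ll|\zeta|^{-7/2}$. By Poisson summation, on any fixed half-line $u\geq c>0$,
\begin{equation}\label{eq:Vor}
F(u)=-u^{-1/2}E(u)+F_1(u).
\end{equation}
Here $F_1$ is a series whose terms are $O(u^{-1}|\xi|^{-5/2})$ and have derivatives $O(u^{-1}|\xi|^{-3/2})$. Hence $F_1(u)\ll1/u$ and $F_1(u)-F_1(v)\ll|u-v|^{1/2}$.

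For $z\in\Z^2\setminus\{0\}$ let $R_z$ be the dilation at which $z$ lies on the boundary of $R_z\B$, and let $\nu:=\sum_zR_z^{-1/2}\delta_{R_z}$. Separating the jumps of $E$ in \eqref{eq:Vor}, we find on the same half-line that
\begin{equation}\label{eq:jumps}
F'=-\nu+F_2',\qquad F_2(u)-F_2(v)\ll u^{1/2}|u-v|+|u-v|^{1/2}\quad(|u-v|\leq1).
\end{equation}

For $Q>0$ and a smooth function $\phi$ on $[0,\infty)$ that vanishes beyond $2$, define
\[
S(u;Q,\phi):=\sum_{\xi\neq0}a(\xi)\phi\Big(\frac{H(\xi)}Q\Big)\e(uH(\xi)).
\]
Let $S^*$ be the same sum over primitive vectors $\xi$, and let $T$ be the corresponding integral over $\R^2$. By homogeneity there is $c_\B>0$ with
\[
T(u;Q,\phi)=c_\B\int_0^\infty\lambda^{-1/2}\phi(\lambda/Q)\e(u\lambda)\dd\lambda.
\]
Put $D:=S-T$ and $D^*:=S^*-6\pi^{-2}T$. All five quantities are trivially $O(Q^{1/2})$. Since $T(mu;Q/m,\phi)=m^{-1/2}T(u;Q,\phi)$, we have
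\begin{equation}\label{eq:Mob}
D(u;Q,\phi)=\sum_{m\geq1}\frac{D^*(mu;Q/m,\phi)}{m^{3/2}},\qquad D^*(u;Q,\phi)=\sum_{m\geq1}\frac{\mu(m)D(mu;Q/m,\phi)}{m^{3/2}}.
\end{equation}
Finally,
\begin{equation}\label{eq:pos}
\Re\big(e^{\pi i/4}T(u;Q,\Lambda)\big)\geq0\qquad(u\in\R,\ Q>0).
\end{equation}
Indeed, for $y>0$ the integral $\int_0^\infty\lambda^{-1/2}e^{-y\lambda}\e(v\lambda)\dd\lambda=\sqrt\pi(y-2\pi iv)^{-1/2}$ has its argument in $(-\pi/4,\pi/4)$. Since $\Lambda(\lambda/Q)\e(u\lambda)$ is an average of the functions $\e(v\lambda)$, we obtain \eqref{eq:pos} on letting $y\to0$.

\subsection{A large value estimate}
The random phase in the next lemma has no constant term. This will allow us to perturb $h$ while keeping its values at prescribed points.

\begin{lem}\label{lem:large}
There is an absolute $\eta>0$ with the following property. Let $Q$ be large, $Q^{2.9}\leq X\leq\exp((\log Q)^4)$ and $\theta_0\in\R$. Write $r=|\xi|$ and $x=\theta_\xi-\theta_0$, and let $|c_\xi|\leq1$. If $t_1,t_2,\dots$ are independent and uniform on $[-1,1]$, then
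\[
Z:=\sum_{\substack{\xi\in\Z^2\\ Q\leq r<2Q,\ |x|\leq1/2}}c_\xi\,\e\Big(\frac{Xr}{Q}\sum_{m\geq1}t_mx^m\Big)
\]
satisfies $\mathbb P(|Z|\geq Q^{3/2-\eta})\leq X^{-16/15}$.
\end{lem}

\begin{proof}
All constants in exponents below are absolute. By symmetry it suffices to keep only the terms with $x\geq0$ and to show that $|Z|\geq V_0:=\frac12Q^{3/2-\eta}$ has probability $O(X^{-15/14}\log Q)$. We shall use that $O((1+A)(1+QB))$ lattice points have $r\in[Q,2Q)$ in an interval of length $A$ and $x$ in an interval of length $B$.

\emph{Step 1: reduction to separated intervals.} Put $K:=\lceil Q^\eta\rceil$, $L:=\lceil2\log X/\log Q\rceil$ and $V_n:=V_0(4L)^{-n}$. Divide $[0,1)$ repeatedly into $K$ equal parts, and let $Z_I$ be the part of $Z$ with $x\in I$.

Suppose that $I$ has length $K^{-n}$ and $|Z_I|\geq V_n$. Call a child $I'$ of $I$ large if $|Z_{I'}|\geq V_n/(2K)$. If $I$ has at least $2L$ large children, we stop. Otherwise some child has $|Z_{I'}|\geq V_{n+1}$, and we pass to it. For $n\leq1/\eta$ we have $V_n\geq Q^{3/2-2\eta}$, whereas $Z_I\ll Q+Q^2|I|$. Hence, starting from $[0,1)$, we stop at an interval
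\[
I=[(k-1)\delta,k\delta),\qquad Q^{-1/2-3\eta}\leq\delta\leq1,\quad1\leq k\leq1/\delta.
\]
Taking every second large child, we obtain children $I_1<\dots<I_L$ with $|Z_{I_j}|\geq Q^{3/2-4\eta}$. They lie at distance at least $\delta/K$ from each other and from the left end of $I$.

For a given $I$, let $p_I$ be the probability that such children exist. There are $O(1)$ possible values of $\delta$, so it is enough to prove that
\begin{equation}\label{eq:pI}
p_I\leq k^{-1}X^{-15/14}.
\end{equation}

\emph{Step 2: a mean value.} Fix $\ell\leq L$ and children $I_1<\dots<I_\ell$ separated as above. Majorize the density of each of $t_1,\dots,t_{2\ell}$ by a fixed integrable function whose Fourier transform is supported in $[-1,1]$. This bounds $\mathbb E\prod_{j\leq\ell}|Z_{I_j}|^2$ by $e^{O(\ell)}$ times the number of tuples $(\xi_j,\xi_j')_{j\leq\ell}$ with $x_j,x_j'\in I_j$ and
\[
\Big|\sum_{j\leq\ell}\big(r_jx_j^m-r_j'(x_j')^m\big)\Big|\leq Q/X\qquad(1\leq m\leq2\ell).
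\]
We first choose all the $\xi_j'$, and then $\xi_\ell,\xi_{\ell-1},\dots,\xi_1$ in this order. Let $n_j$ be the largest possible number of choices for $\xi_j$ that extend to a solution. By Markov's inequality and a union bound over the children,
\begin{equation}\label{eq:Markov}
p_I\leq Q^{O(\eta\ell)}(\delta/Q)^\ell\, n_1\cdots n_\ell.
\end{equation}

Set $\omega_j:=(4K/\delta)^{2j}/(kX)$. We claim that
\begin{equation}\label{eq:nj}
n_j\ll1\ \text{ if }\omega_j\leq1/Q,\qquad n_j\ll\min(Q,1+Q\omega_j)(1+Q\delta^2\omega_j)\ \text{ if }j\geq2.
\end{equation}
Let $(\xi_i)$ and $(\tilde\xi_i)$ be two solutions with the same $(\xi_i')$ that agree for $i>j$, and suppose that $x_j\geq\tilde x_j$. Consider
\[
\Pi(x):=x\prod_{i<j}(x-x_i)(x-\tilde x_i).
\]
Both $\Pi(x)$ and $(x-\tilde x_j)\Pi(x)$ vanish at $0$, have degree at most $2\ell$, and have coefficients whose absolute values sum to at most $4^j/2$. Subtracting the two systems of inequalities therefore gives
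\[
r_j\Pi(x_j)(x_j-\tilde x_j)\leq4^jQ/X,\qquad|r_j\Pi(x_j)-\tilde r_j\Pi(\tilde x_j)|\leq4^jQ/X.
\]
On $I_j$ we have $\Pi\geq k(\delta/K)^{2j-1}$. With $\tau:=\delta\omega_j/(4^jK)$ and $y:=1-\Pi(\tilde x_j)/\Pi(x_j)$ it follows that
\[
x_j-\tilde x_j\leq\tau,\qquad|r_j-\tilde r_j+\tilde r_jy|\leq Q\tau.
\]
All zeros of $\Pi$ lie to the left of $I_j$, and $0<\Pi'/\Pi\leq2jK/\delta$ on $I_j$. Hence $0\leq y\leq\omega_j$ and $|r_j-\tilde r_j|\leq3Q\omega_j$. This proves the first bound in \eqref{eq:nj}.

If $j\geq2$, then also $\Pi'/\Pi\geq1/\delta$ on $I_j$, so that $x_j-\tilde x_j\leq2\delta y$. When $|r_j-\tilde r_j|\leq1$ we deduce that $x_j-\tilde x_j\leq2\delta^2\omega_j+2/Q$. Splitting the range of $r_j$ into unit intervals gives the second bound.

\emph{Step 3: the choice of $\ell$.} The $\omega_j$ increase, $\omega_1\leq1/Q$ and $\delta^2\omega_j=16K^2\omega_{j-1}$. We insert \eqref{eq:nj} into \eqref{eq:Markov} in three cases.

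If $\omega_L\leq1/Q$, take $\ell=L$. Then $p_I\leq\delta Q^{-3L/4}\leq k^{-1}X^{-3/2}$.

If $\omega_{\ell-1}\leq1/Q<\omega_\ell$ for some $3\leq\ell\leq L$, take this $\ell$. Then $n_\ell\ll K^2Q\omega_\ell$, and so
\[
p_I\leq\frac{Q^{1+O(\eta\ell)}}{kX(Q\delta)^\ell}\leq\frac{Q^{1-\ell/2+O(\eta\ell)}}{kX}\leq\frac{Q^{-\ell/7}}{kX}.
\]
Since $\omega_\ell>1/Q$ implies $X\leq Q^{2\ell}$, we get \eqref{eq:pI}.

If $\omega_2>1/Q$, take $\ell=3$. Then $n_2\ll K^2Q\omega_2$ and $n_3\ll K^2Q^2\omega_2$. Thus
\[
p_I\leq Q^{O(\eta)}\delta^3\omega_2^2\leq Q^{5/2+O(\eta)}(kX)^{-2},
\]
and \eqref{eq:pI} follows from $X\geq Q^{2.9}$.
\end{proof}

\subsection{Construction of the oval}
Fix $\kappa\in(1/2,1)$ with $1/(2\kappa)\leq1/2+\varepsilon$, and set
\[
\sigma_i:=2^{-i^2},\qquad q_0:=1,\qquad q_J:=q_{J-1}\cdot\lceil2^{\kappa J}\rceil!\,.
\]
Then $\log q_J\asymp J2^{\kappa J}$, and every $m\leq2^{J/2}$ divides $q_J/q_{J-1}$. A primitive vector has \emph{level} $i$ if $2^i\leq|\xi|<2^{i+1}$. The arguments of two primitive vectors of level at most $i$ differ by more than $4^{-i-1}$.

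After dilating the given oval by an integer, we may assume that $h>2$. Let $i_0$ be large. By an arbitrarily small change of $h$ we make $H(\xi)$ rational at the finitely many primitive vectors of level less than $i_0$. For $i=i_0,i_0+1,\dots$ we then modify $h$ in two steps.

\emph{(a) Perturbation.} Partition the circle into $O(4^i)$ arcs $A$ of length at most $4^{-i-2}$, with midpoints $c_A$. The support of $\psi(4^{i+2}(\theta-c_A))$ contains the argument of at most one primitive vector of level less than $i$. Call this argument $\theta_A$, and put $\theta_A:=c_A$ if there is none. Add to $h$ the function
\[
\sigma_i\sum_A\psi\big(4^{i+2}(\theta-c_A)\big)\sum_{m\geq1}t_{i,A,m}(\theta-\theta_A)^m,
\]
where the $t_{i,A,m}$ are uniform on $[-1,1]$.

\emph{(b) Rounding.} For each primitive $\xi$ of level $i$, let $H_1(\xi)$ be the value of $H(\xi)$ after step (a). Let $y_\xi$ be uniform on $[0,1]$. Using one more uniform variable, choose an integer $J(\xi)\geq1$ that equals $J$ with probability $w(H_1(\xi)/2^J)$. Add to $h$ the multiple of $\psi(4^{i+2}(\theta-\theta_\xi))$ that makes
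\[
H(\xi)=q_{J(\xi)}^{-1}\big\lfloor q_{J(\xi)}\big(H_1(\xi)+\sigma_iy_\xi\big)\big\rfloor.
\]

All the uniform variables are taken to be independent. Once set in step (b), the value $H(\xi)$ is never changed. As long as $h\geq1$, the probabilities in (b) sum to $1$ and $J(\xi)>i$, so the rounding error is at most $1/q_i\leq\sigma_i$. Stage $i$ therefore changes $h$ by $O_n(\sigma_i4^{i(n+1)})$ in $C^n$, for every $n$.

If $i_0$ is large enough, it follows that $1\leq h\ll1$ throughout, and that for every outcome the construction converges to an oval $\B$ in the prescribed neighbourhood. Its frequencies are rational. From now on $H$, $a$, $S$, $D$ and so on refer to $\B$.

\begin{lem}\label{lem:cancel}
Almost surely, $S(u;Q,\phi)\ll Q^{-\eta}$ whenever $Q\geq1$ and $Q^{1.95}\leq|u|\leq\exp((\log Q)^3)$. The bound is uniform for $\phi$ in any $C^\infty$-bounded family of functions supported in $[1/2,2]$.
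\end{lem}

\begin{proof}
Let $Q$ be a large power of $2$. Let $u\in Q^{-1}\Z$ satisfy $Q^{1.92}\leq u\leq\exp((\log Q)^{7/2})$, and let $z\in\Z^2$ satisfy $|z|\leq Q^{1/20}$. We first consider the inequality
\begin{equation}\label{eq:event}
\Big|\sum_{Q\leq|\xi|<2Q}\e\Big(\frac{z\cdot\xi}{8Q}\Big)\e(uH(\xi))\Big|\leq Q^{3/2-\eta/2},
\end{equation}
with the $\eta$ of Lemma \ref{lem:large}.

Put $j:=\lceil(\log u)^{1/4}\rceil$, so that $4^j=Q^{o(1)}$ and $\sigma_j=u^{-o(1)}$. Let $\tilde h$ be the function obtained by omitting the floor in step (b) at all stages $i\geq j$. Then $h-\tilde h\ll1/q_j\ll u^{-3}$, so replacing $h$ by $\tilde h$ changes the sum by $O(1)$. On an arc $A$ of stage $j$, the function $\tilde h$ is the sum of $\sigma_j\sum_mt_{j,A,m}(\theta-\theta_A)^m$ and a function independent of these $t_{j,A,m}$. We condition on the latter function and apply Lemma \ref{lem:large} with $X=\sigma_juQ$. Summing over the arcs, we see that \eqref{eq:event} fails with probability at most $(uQ)^{-16/15+o(1)}$.

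The sum of these probabilities over $u$ and $z$ is $O(Q^{-1/20})$. By the Borel--Cantelli lemma, almost surely \eqref{eq:event} holds for all large $Q$ and all $u,z$ as above.

Now let $W$ be smooth on the annulus $1\leq|x|\leq2$. Extend it to a smooth function with period lattice $8\Z^2$ and expand it in a Fourier series. The terms with $|z|>Q^{1/20}$ are negligible, and so
\[
\sum_{Q\leq|\xi|<2Q}W(\xi/Q)\e(uH(\xi))\ll Q^{3/2-\eta/2},
\]
uniformly for $W$ in $C^\infty$-bounded families. For $|v|\leq1/Q$ the factor $\e(vH(\xi))$ can be absorbed into $W(\xi/Q)$, which removes the restriction $u\in Q^{-1}\Z$. Negative $u$ are handled by conjugation. Finally, $Q^{3/2}S(u;Q,\phi)$ is a sum of $O(1)$ sums of this kind, at scales comparable to $Q$.
\end{proof}

Next we group the primitive vectors of level at least $i_0$ by their denominators. The function
\[
g_J(u):=\sum_{J(\xi)=J}a(\xi)\e(uH(\xi))
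\]
has period $q_J$, and it involves only vectors with $|\xi|<2^J$.

\begin{lem}\label{lem:class}
Almost surely, for all $J\geq1$ and $|u|\leq q_J/2$,
\[
g_J(u)=\mathbf 1_{|u|\leq4^{J^2}}\,S^*(u;2^J,w)+O(2^{-\eta J}).
\]
\end{lem}

\begin{proof}
Let $Q:=2^J$ be large. As $w(\lambda)\ll\lambda^2$, the vectors with $|\xi|<Q^{3/4}$ contribute $O(Q^{-1/8})$ to $S^*$. The sum of $|\xi|^{-3/2}$ over those of them with $J(\xi)=J$ has expectation $O(Q^{-1/8})$. Hence this sum is almost surely $O(Q^{-1/10})$.

For the primitive vectors with $Q^{3/4}\leq|\xi|<Q$, and for fixed $u$ and $n\in\Z$, put
\[
Y_\xi:=\Big(\mathbf 1_{J(\xi)=J}-\mathbf 1_{|u|\leq4^{J^2}}\,w(H_1(\xi)/Q)\Big)|\xi|^{-3/2}e^{in\theta_\xi}\e(uH(\xi)).
\]
Reveal the random variables in the order of the construction, taking the pairs $(y_\xi,J(\xi))$ one at a time. We claim that the conditional mean of $Y_\xi$ is $O(Q^{-3})$. Let $j$ be the level of $\xi$, so that $3J/4-1\leq j<J$.

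If $|u|\leq4^{J^2}$, replacing $H(\xi)$ by $H_1(\xi)+\sigma_jy_\xi$ costs $O(4^{J^2}/q_j)$, and after this replacement the mean is zero. If $4^{J^2}<|u|\leq q_J/2$, we condition on $J(\xi)=J$. The mean of $\e(uH(\xi))$ is then, apart from two end terms, $(\sigma_jq_J)^{-1}$ times a geometric sum with ratio $\e(u/q_J)$. It is therefore $O(1/(\sigma_j|u|))=O(2^{-J^2})$. This proves the claim.

We also have $|Y_\xi|\leq Q^{-9/8}$, and the conditional variances sum to $O(Q^{-2}\sum_{0<|\xi|<Q}|\xi|^{-1})=O(1/Q)$. Freedman's inequality \cite{Fr} states that a real martingale starting at $0$, with increments bounded by $b$ and total conditional variance at most $v$, exceeds $y$ in modulus with probability at most $2\exp(-y^2/(2v+2by))$. Consequently
\[
\mathbb P\Big(\Big|\sum Y_\xi\Big|>Q^{-\eta}\Big)\ll\exp(-cQ^{1-2\eta}).
\]
There are $\exp(O(JQ^\kappa))$ pairs $(u,n)$ with $u\in Q^{-3}\Z$, $|u|\leq q_J/2$ and $|n|\leq Q$. If $2\eta<1-\kappa$, then almost surely $\sum Y_\xi\ll Q^{-\eta}$ for all these pairs and all $J$.

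In each of the two ranges of $u$, the derivative of $\sum Y_\xi$ is $O(Q^{3/2})$, so the bound extends to all real $|u|\leq q_J/2$. It remains to expand the smooth function $\rho^{1/2}$ in a Fourier series and to note that $w(H_1(\xi)/Q)=w(H(\xi)/Q)+O(\sigma_j)$.
\end{proof}

\subsection{Bounds for the chosen oval}
We now fix an outcome for which Lemmas \ref{lem:cancel} and \ref{lem:class} hold. The rest of the proof of Theorem \ref{thm:main} is deterministic.

\begin{lem}\label{lem:det}
\textup{(i)} Let $\phi$ be fixed, with $\phi(0)=0$. If $Q\geq1$ and $|u|\leq\exp((\log Q)^{5/2})$, then
\[
|D(u;Q,\phi)|+|D^*(u;Q,\phi)|\ll Q^{-\eta}+(1+|u|)^{-\eta}.
\]
\textup{(ii)} If $1\leq Q_1\leq Q_2$ are powers of $2$ and $|u|\leq2Q_1$, then
\[
\Re\Big(e^{\pi i/4}\big(D(u;Q_2,\Lambda)-D(u;Q_1,\Lambda)\big)\Big)\geq-O\big((1+|u|)^{-\eta}\big).
\]
For $u\geq0$ the left-hand side is $O((1+u)^{-\eta})$.
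\end{lem}

For bounded $Q$ the estimate in (i) is trivially true for all $u$. Its range condition therefore needs to be checked only for large $Q$.

\begin{proof}
If $\phi(0)=0$, the functions $\phi_n(\lambda):=2^n\phi(2^{-n}\lambda)\beta(\lambda)$ form a $C^\infty$-bounded family supported in $[1/2,2]$, and
\begin{equation}\label{eq:dyadic}
S(u;Q,\phi)=\sum_{n\geq-1}2^{-n}S(u;2^{-n}Q,\phi_n).
\end{equation}
The same identity holds for $D$. In both, the terms with $2^n>Q^{1/2}$ contribute $O(Q^{-1/4})$.

Choose $c\in(0,1)$ with $c|\nabla H|\leq1/2$. For $\phi$ supported in $[1/2,2]$ and $Q\geq1$ we have
\begin{equation}\label{eq:easy}
D(u;Q,\phi)\ll1/Q\quad(|u|\leq c),\qquad T(u;Q,\phi)\ll1/Q\quad(|u|\geq c).
\end{equation}
Both bounds follow by partial integration, the first one after Poisson summation.

Let now $u\geq c$ and $Q\geq1$. For $\Phi\in C_c^\infty(\R)$ put $\check\Phi(v):=\int\Phi(\lambda)\e(\lambda v)\dd\lambda$. Let $\nu_u$ be the non-negative measure $\psi(4(v-u)/c)\dd\nu(v)$. Testing $F'$ against $\check\Phi(Q(u-v))$ gives
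\begin{equation}\label{eq:test}
\begin{split}
\pi i\sum_{\xi\neq0}\sum_\pm\pm a(\xi)&\frac{H(\xi)}Q\Phi\Big(\frac{\pm H(\xi)}Q\Big)e^{\pm\pi i/4}\e(\pm uH(\xi))\\
&=-\int\check\Phi(Q(u-v))\dd\nu_u(v)+O\big(u^{1/2}Q^{-1}+Q^{-1/2}\big).
\end{split}
\end{equation}
Indeed, the part of the test function that carries the factor $1-\psi(4(v-u)/c)$ has Fourier transform $O(Q^{-1}(1+|\lambda|)^{-3})$, so it contributes $O(1/Q)$. On the other part we use \eqref{eq:jumps} and integrate by parts against $F_2(v)-F_2(u)$.

We first apply \eqref{eq:test} with $u$ large, $Q=u^{0.51}$ and $\Phi=\Lambda$. The left-hand side is $O(|S(u;Q,\lambda\Lambda(\lambda))|)$. This is $O(u^{-\eta})$ by \eqref{eq:dyadic} and Lemma \ref{lem:cancel}, because $0.51\cdot1.95<1$. Since $\check\Lambda\geq0$ and $\check\Lambda(0)>0$, it follows that $\nu([u,u+u^{-0.51}])\ll u^{-\eta}$. Hence, for all $u\geq c$ and $Q\gg u^{0.51}$,
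\begin{equation}\label{eq:mass}
\int(1+Q|u-v|)^{-2}\dd\nu_u(v)\ll u^{-\eta}.
\end{equation}

To prove (i), suppose first that $\phi$ is supported in $[1/2,2]$. Taking $\Phi(\lambda)=\phi(\lambda)/\lambda$ in \eqref{eq:test}, with $\Phi=0$ on the negative axis, we get
\begin{equation}\label{eq:local}
e^{\pi i/4}S(u;Q,\phi)=\frac i\pi\int\check\Phi(Q(u-v))\dd\nu_u(v)+O\big(u^{1/2}Q^{-1}+Q^{-1/2}\big).
\end{equation}
By \eqref{eq:mass} this is $O(u^{-\eta})$ for $c\leq u\leq Q^{1.95}$. Together with \eqref{eq:easy}, Lemma \ref{lem:cancel} and conjugation, this gives the bound for $D$ whenever $|u|\leq\exp((\log Q)^3)$. By \eqref{eq:dyadic} the bound extends to all $\phi$ with $\phi(0)=0$ when $|u|\leq\exp((\log Q)^3/8)$. For $D^*$ we insert this into \eqref{eq:Mob} for $m\leq Q^{2/3}$. The remaining $m$ trivially contribute $O(Q^{-1/6})$.

To prove (ii), we apply (i) to $\Lambda-\psi$. This allows us to replace the difference in question by $\sum_QD(u;Q,\beta)$, where $Q$ runs over the powers of $2$ in $(Q_1,Q_2]$. For $|u|\leq c$ the sum is $O(1)$ by \eqref{eq:easy}. For $|u|\geq c$ we may replace $D$ by $S$, again by \eqref{eq:easy}.

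Let $u\geq c$ and $\Phi(\lambda)=\beta(\lambda)/\lambda$. Then $\check\Phi(0)>0$ and
\[
\sum_Q\check\Phi(Qv)=\check\Phi(0)\,\#\{Q:Q|v|\leq1\}+O\big((1+Q_1|v|)^{-2}\big).
\]
Thus \eqref{eq:local} and \eqref{eq:mass} give a real number $B\geq0$ with
\[
e^{\pi i/4}\sum_QS(u;Q,\beta)=iB+O(u^{-\eta}).
\]
The real part is $O(u^{-\eta})$, as required. Conjugating and multiplying by $i$, we obtain
\[
e^{\pi i/4}\sum_QS(-u;Q,\beta)=B+O(u^{-\eta}),
\]
which settles the case of negative arguments.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put
\[
G_N(R):=\Re\Big(e^{\pi i/4}\sum_{J\leq N}\sum_{m\geq1}m^{-3/2}g_J(mR)\Big).
\]
As $N\to\infty$, these functions converge in the sense of distributions to $F$ minus a bounded function, which comes from the multiples of the primitive vectors of level less than $i_0$. In view of \eqref{eq:Vor} and the right-continuity of $E$, it suffices to prove that
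\begin{equation}\label{eq:goal}
-O(1)\leq G_N(R)\leq O\big((\log R)^{1/(2\kappa)}\big)
\end{equation}
uniformly in $N$ and $R\geq2$.

Let $\langle x\rangle_J\in(-q_J/2,q_J/2]$ be the residue of $x$ modulo $q_J$. We write
\[
g_J(x)=T_J(\langle x\rangle_J)+g_J^\circ(x),\qquad T_J(u):=6\pi^{-2}T(u;2^J,w).
\]
Partial integration gives $T_J(u)\ll2^{-J/2}$ for $|u|\geq1$. Lemmas \ref{lem:class} and \ref{lem:det}(i) then show that, for all $x$,
\begin{equation}\label{eq:gcirc}
g_J^\circ(x)\ll2^{-\eta J}+(1+|\langle x\rangle_J|)^{-\eta}.
\end{equation}

\emph{The terms $T_J$.} Fix $x=mR$. The $J\leq N$ with $|\langle x\rangle_J|<1$ form an initial segment $1\leq J\leq J^*$, on which $\langle x\rangle_J$ has a constant value $u$. The other $J$ contribute $O(1)$. By the definition of $w$ the sum telescopes:
\[
\sum_{J\leq N}T_J(\langle x\rangle_J)=6\pi^{-2}T(u;2^{J^*},\Lambda)+O(1).
\]
By \eqref{eq:pos}, the total contribution of the terms $T_J$ to $G_N(R)$ is at least $-O(1)$.

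\emph{The terms $g_J^\circ$.} Put
\[
\Psi_J:=\Re\Big(e^{\pi i/4}\sum_{m\geq1}m^{-3/2}g_J^\circ(mR)\Big),\qquad u_J:=\langle R\rangle_J.
\]
Each $\Psi_J$ is $O(1)$, so we may assume that $J$ exceeds a large constant. Split the range of $J$ into maximal \emph{blocks} of consecutive integers on which $u_J$ has a constant value $u$. If $u_J\neq u_{J-1}$, then $|u_J|\geq q_{J-1}/2$. Hence
\begin{equation}\label{eq:blocks}
\sum_{\text{blocks}}(1+|u|)^{-\eta}\ll1.
\end{equation}
Call $J$ \emph{resonant} if $|u_J|\leq2^J$.

Suppose that $J$ is not resonant. By \eqref{eq:gcirc}, the $m$ with $m>2^{J/2}$ or $|\langle mR\rangle_J|>2^{J/2}$ contribute $O(2^{-\eta J/2})$ to $\Psi_J$. Any other $m$ divides $q_J/q_{J-1}$, and so $u_{J-1}=\langle mR\rangle_J/m$. In that case $u_{J-1}\neq u_J$ and $|\langle mR\rangle_J|\geq|u_{J-1}|$. Therefore
\[
\Psi_J\ll2^{-\eta J/2}+\mathbf 1_{u_J\neq u_{J-1}}(1+|u_{J-1}|)^{-\eta}.
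\]
By \eqref{eq:blocks}, the sum of $|\Psi_J|$ over the non-resonant $J$ is $O(1)$.

The resonant $J$ in a block with value $u$ form an interval $[J_1,J_2]$, and $|u|\leq2^{J_1}$. For such $J$ and $m\leq4^J$, Lemma \ref{lem:class} gives
\[
g_J^\circ(mR)=g_J^\circ(mu)=D^*(mu;2^J,w)+O(2^{-\eta J}).
\]
After weighting by $m^{-3/2}$, the $m>4^J$ contribute $O(2^{-J/2})$ to the sums of both $g_J^\circ$ and $D^*$. Telescoping again, we find that
\[
\sum_{J=J_1}^{J_2}\Psi_J=\Re\Big(e^{\pi i/4}\big(V(2^{J_2})-V(2^{J_1-1})\big)\Big)+O(2^{-\eta J_1}),\qquad V(Q):=\sum_{m\geq1}\frac{D^*(mu;Q,\Lambda)}{m^{3/2}}.
\]
With $\Lambda_1(\lambda):=-\lambda\Lambda'(\lambda)$, the first identity in \eqref{eq:Mob} gives
\[
V(Q)-D(u;Q,\Lambda)=\sum_{m\geq1}m^{-3/2}\int_{Q/m}^QD^*(mu;Y,\Lambda_1)\frac{\mathrm dY}Y.
\]
The ranges $m>Q^2$ and $Y<Q^{1/4}$ trivially contribute $O(Q^{-1/4})$; note that the second forces $m>Q^{3/4}$. Since $|u|\leq2Q$, Lemma \ref{lem:det}(i) applies to the rest. As $\sum m^{-3/2}\log m$ converges, we obtain
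\[
V(Q)=D(u;Q,\Lambda)+O\big((1+|u|)^{-\eta}\big).
\]
Lemma \ref{lem:det}(ii) now shows that $\sum_{J=J_1}^{J_2}\Psi_J\geq-O((1+|u|)^{-\eta})$. Summing over the blocks by \eqref{eq:blocks} proves the lower bound in \eqref{eq:goal}.

\emph{The upper bound.} Let $J_R$ be the least $J$ with $q_J>2R$. The terms of $G_N(R)$ with $J\leq J_R$ are trivially $O(2^{J_R/2})=O((\log R)^{1/(2\kappa)})$ in total. For $J\geq J_R$ we have $u_J=R>0$. The argument above and the last assertion of Lemma \ref{lem:det} therefore give $\sum_{J_R<J\leq N}\Psi_J\ll1$.

Finally, let $J>J_R$. If $|\langle mR\rangle_J|<1$, then $m\geq q_J/(2R)\geq q_J/q_{J-1}\gg4^J$. Hence $\sum_mm^{-3/2}|T_J(\langle mR\rangle_J)|\ll2^{-J/2}$, which is summable. This completes the proof of \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trade}]
Now $\B$ is an arbitrary oval. Let $X$ be large, write $M_\pm=M_\pm(X)$, and fix $s\in(5/2,3)$. Put $\gamma:=(s-5/2)/2$, and let $\|y\|$ be the distance from $y$ to $\Z$. For $Q\geq1$ define
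\[
F_Q^\pm(x):=\Re\Big(e^{\pi i/4}\sum_{\xi\neq0}a(\xi)\Big(1\mp\frac{iH(\xi)}Q\Big)^{-s}\e(xH(\xi))\Big).
\]
The series converges absolutely and is $O(Q^{1/2})$. It is the average of $F(x\pm v/Q)$ against the Gamma density $(2\pi)^sv^{s-1}e^{-2\pi v}/\Gamma(s)$ on $v>0$. From \eqref{eq:Vor} we deduce that
\begin{equation}\label{eq:avg}
F_Q^+(x)\geq-O(M_+),\qquad F_Q^-(x)\leq O(M_-)\qquad(3\leq x\leq X/2).
\end{equation}
To see this, insert a smooth cutoff that is supported in $[1,X]$ and equals $1$ on $[2,X-1]$. The discarded part of the kernel has Fourier transform $O(\lambda^{-2})$, so it contributes $O(1)$.

Comparison with an integral gives $\sum_{H(\xi)\leq\lambda}a(\xi)=2c_\B\lambda^{1/2}+O(1)$. Rotating the contour shows that $\int_0^\infty\lambda^{-1/2}(1\mp i\lambda)^{-s}\dd\lambda$ is a positive multiple of $e^{\pm\pi i/4}$. Hence, by partial summation,
\begin{equation}\label{eq:zero}
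F_Q^+(0)=O(1),\qquad F_Q^-(0)=c_1Q^{1/2}+O(1),\qquad c_1>0.
\end{equation}

\emph{Step 1: resonance spreads to higher frequencies.} We claim that there is $B=B(s)\geq1$ with the following property. If $Q\geq B$, $3\leq x\leq XQ^{-B}$ and $\|xH(\xi)\|\leq Q^{-B}$ whenever $H(\xi)\leq Q$, then
\begin{equation}\label{eq:spread}
\sum_{H(\xi)>Q}a(\xi)\Big(\frac Q{H(\xi)}\Big)^s\|xH(\xi)\|^\gamma\ll M_+.
\end{equation}
Write $1-(1-z)^\gamma=\sum_{n\geq1}p_nz^n$ for $|z|\leq1$. The $p_n$ are positive, their sum is $1$, and $\sum_{n>N}p_n\ll N^{-\gamma}$. Choose $A\geq1$ with $s(\pi/2-\arctan A)\leq\pi\gamma/4$, and let $B\geq\max(A,1/\gamma)$. Using \eqref{eq:zero}, \eqref{eq:avg} for $n\leq Q^B/2$ and the trivial bound for larger $n$, we obtain
\[
F_{Q/A}^+(0)-\sum_{n\geq1}p_nF_{Q/A}^+(nx)\leq O(M_+).
\]
The left-hand side equals
\[
\sum_{\xi\neq0}a(\xi)\,\Re\Big(e^{\pi i/4}\Big(1-\frac{iAH(\xi)}Q\Big)^{-s}\big(1-\e(xH(\xi))\big)^\gamma\Big).
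\]
The terms with $H(\xi)\leq Q$ contribute $O(Q^{1/2-B\gamma})=O(1)$. In every other non-zero term the last factor has argument at most $\pi\gamma/2$ in modulus. Since $\pi/4+s\pi/2=3\pi/2+\pi\gamma$, the argument of the whole product lies in $[3\pi/2+\pi\gamma/4,\ 3\pi/2+3\pi\gamma/2]$. Its real part is thus at least a positive constant times its modulus, and \eqref{eq:spread} follows.

\emph{Step 2: a cheaper form of Dirichlet's theorem.} Fix $n_0$ with $2^{n_0}\geq B$. For a small constant $c_2>0$, let $Q=2^n$ be the largest power of $2$ such that
\[
M_+Q^{3/2}(\log\log X)^2\leq c_2\log X.
\]
We may assume that $n>n_0$, since otherwise the theorem is trivial. For $n_0\leq j\leq n$ put $\delta_j:=Q^{-B}(4Q^B)^{j-n}$, so that $\log(1/\delta_j)\ll(\log Q)^2$.

We construct decreasing sets $\mathcal S_j$ of multiples of $3$ in $[1,\delta_{n_0}X]$ such that
\[
\|(x-x')H(\xi)\|\leq\delta_j\qquad(x,x'\in\mathcal S_j,\ H(\xi)\leq2^j).
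\]
The pigeonhole principle provides $\mathcal S_{n_0}$ with at least $X\exp(-O((\log Q)^2))$ elements.

Suppose that $\mathcal S_j$ is given, with least element $x_0$, and let $x\in\mathcal S_j\setminus\{x_0\}$. Put $N:=\lfloor Q^{-B}/\delta_j\rfloor$. Step 1 applies at scale $2^j$ to each of the points $k(x-x_0)$, $1\leq k\leq N$. If $\|y\|\geq1/N$, then $|\sum_{k\leq N}\e(ky)|\leq N/2$, and so the mean of $\|ky\|^\gamma$ over $k\leq N$ is $\gg1$. Averaging \eqref{eq:spread} over $k$ therefore shows that only $O(M_+2^{3j/2})$ vectors satisfy
\[
2^j<H(\xi)\leq2^{j+1},\qquad\|(x-x_0)H(\xi)\|>\delta_{j+1}/2.
\]
For each $x\in\mathcal S_j$, record these vectors together with the position of $(x-x_0)H(\xi)$ modulo $1$ in a fixed partition into $\lceil1/\delta_{j+1}\rceil$ equal intervals. There are at most $\exp(O(M_+2^{3j/2}(\log Q)^2))$ possible records. We let $\mathcal S_{j+1}$ be a largest set of elements with the same record.

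In the end $\#\mathcal S_n\geq X\exp(-O(M_+Q^{3/2}(\log Q)^2))\geq2$, if $c_2$ is small. The difference of two elements of $\mathcal S_n$ is a point $x$ that satisfies the hypotheses of Step 1 at scale $Q$.

\emph{Step 3: conclusion.} For this $x$ and any $Y\geq1$, \eqref{eq:spread} gives
\[
F_Y^-(x)-F_Y^-(0)\ll1+\sum_{H(\xi)>Q}a(\xi)\Big(\frac Y{H(\xi)}\Big)^s\|xH(\xi)\|\ll1+M_+(Y/Q)^s.
\]
Define $Y$ by $Y^{s-1/2}=c_3Q^s/M_+$, with a small constant $c_3>0$. Then \eqref{eq:avg} and \eqref{eq:zero} yield $M_-\gg Y^{1/2}$, which is also trivially true if $Y<1$. Thus $M_-^{2s-1}M_+\gg Q^s$. By the choice of $Q$, this means that
\[
M_-^3M_+^{(2s+3)/(2s-1)}\gg\Big(\frac{\log X}{(\log\log X)^2}\Big)^{2s/(2s-1)}.
\]
The exponent of $M_+$ is less than $2$. The theorem follows on taking $s$ close to $5/2$.
\end{proof}

\section{Applications}\label{sec:app}

We start with the circle problem.

\begin{proof}[Proof of Corollary \ref{cor:circle}]
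Since $P(R^2)=E(R)$, the hypothesis gives $M_-(X)\ll(\log X)^\alpha$. By Theorem \ref{thm:trade}, $M_+(X)\gg(\log X)^{5/8-3\alpha/2-\varepsilon}$. For small $\varepsilon$ this tends to infinity, which proves the first assertion. The second follows on letting $\alpha$ decrease to $1/4$.
\end{proof}

The same proof applies to every ellipse, whether rational or not. It also gives an unconditional alternative. Either $P(x)=\Omega_+(x^{1/4}(\log x)^\delta)$ for some $\delta>0$, or $P(x)=\Omega_-(x^{1/4}(\log x)^{5/12-\varepsilon})$ for every $\varepsilon>0$. In the second case the conjectures of \cite{So,La1} would fail by a power of $\log x$.

Our second application concerns the value distribution of the remainder. Bleher \cite{Bl} proved that $E(R)/R^{1/2}$ has a limiting distribution for every oval.

\begin{cor}\label{cor:dist}
Let $\varepsilon>0$. There is a dense set of ovals for which the limiting distribution of $E(R)/R^{1/2}$ is supported on a half-line $(-\infty,C]$, and for which
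\[
0<\limsup_{R\to\infty}\frac{E(R)}{R^{1/2}}<\infty,\qquad(\log X)^{5/12-\varepsilon}\ll M_-(X)\ll(\log X)^{1/2+\varepsilon}.
\]
\end{cor}

\begin{proof}
Take the ovals of Theorem \ref{thm:main}. The two lower bounds follow from \eqref{eq:known} and Theorem \ref{thm:trade}.
\end{proof}

For these ovals, then, the exponent $1/4$ suggested by a model with independent phases is wrong in both directions.

\section{The role of Kronecker's theorem}\label{sec:Kron}

The ovals of Theorem \ref{thm:main} must have linear relations among their frequencies. This follows from the classical use of Kronecker's theorem, as in \cite{In}, which we recall briefly.

Suppose that the numbers $H(\xi)$, with $\xi$ primitive, are linearly independent over $\mathbb Q$. Collecting the multiples of each primitive vector, we can write
\[
F_Q^+(x)=\sum_{\xi\text{ primitive}}a(\xi)f_\xi(xH(\xi)).
\]
The series converges uniformly, and each $f_\xi$ is continuous, $1$-periodic and of mean zero. Hence
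\[
\min f_\xi\leq-|\widehat{f_\xi}(1)|=-\tfrac12|1-iH(\xi)/Q|^{-s}.
\]
By Kronecker's theorem,
\[
\liminf_{x\to\infty}F_Q^+(x)=\sum_{\xi\text{ primitive}}a(\xi)\min f_\xi\leq-cQ^{1/2}
\]
with $c>0$ independent of $Q$. In view of \eqref{eq:avg}, $M_+(X)$ is unbounded.

Each non-trivial integer relation among the $H(\xi)$, with $\xi$ primitive, defines a closed and nowhere dense set of ovals. The ovals with bounded $M_+$ therefore form a meagre set, and by Theorem \ref{thm:main} this set is dense. Large negative values of $E(R)/R^{1/2}$ follow from the positivity of the coefficients in \eqref{eq:F}. Large positive values depend on the arithmetic of the frequencies, and a proof of Hardy's claim will have to use a property of the numbers $\sqrt n$ that does not survive small smooth deformations of the circle.

\begin{thebibliography}{99}

\bibitem{Bl} P. M. Bleher, On the distribution of the number of lattice points inside a family of convex ovals, \emph{Duke Math. J.} \textbf{67} (1992), 461--481.

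\bibitem{BG} J. Bourgain and L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, \emph{Geom. Funct. Anal.} \textbf{21} (2011), 1239--1295.

\bibitem{CK} K. Corr\'adi and I. K\'atai, A comment on K. S. Gangadharan's paper entitled ``Two classical lattice point problems'', \emph{Magyar Tud. Akad. Mat. Fiz. Oszt. K\"ozl.} \textbf{17} (1967), 89--97.

\bibitem{Fr} D. A. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} \textbf{3} (1975), 100--118.

\bibitem{Hf} J. L. Hafner, New omega theorems for two classical lattice point problems, \emph{Invent. Math.} \textbf{63} (1981), 181--186.

\bibitem{Ha} G. H. Hardy, On Dirichlet's divisor problem, \emph{Proc. London Math. Soc. (2)} \textbf{15} (1916), 1--25.

\bibitem{He} C. S. Herz, Fourier transforms related to convex sets, \emph{Ann. of Math. (2)} \textbf{75} (1962), 81--92.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

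\bibitem{Hu} M. N. Huxley, Exponential sums and lattice points III, \emph{Proc. London Math. Soc. (3)} \textbf{87} (2003), 591--609.

\bibitem{In} A. E. Ingham, On two classical lattice point problems, \emph{Proc. Cambridge Philos. Soc.} \textbf{36} (1940), 131--138.

\bibitem{IKKN} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner and W. G. Nowak, Lattice points in large regions and related arithmetic functions: recent developments in a very classic topic, arXiv:math/0410522.

\bibitem{Kr} S. Krupi\v cka, On the number of lattice points in multidimensional convex bodies, \emph{Czechoslovak Math. J.} \textbf{7} (1957), 524--552.

\bibitem{La1} Y. Lamzouri, On the distribution of the error terms in the divisor and circle problems, \emph{Int. Math. Res. Not. IMRN} \textbf{2025}, no.~3, 1--17.

\bibitem{La2} Y. Lamzouri, Sharp omega results for the divisor and circle problems, arXiv:2605.21476.

\bibitem{Ma} K. Mahatab, Omega results for the divisor and circle problems using the resonance method, \emph{Ramanujan J.}

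\bibitem{No} W. G. Nowak, An $\Omega$-estimate for the lattice rest of a convex planar domain, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{100} (1985), 295--299.

\bibitem{So} K. Soundararajan, Omega results for the divisor and circle problems, \emph{Int. Math. Res. Not. IMRN} \textbf{2003}, no.~36, 1987--1998.

\bibitem{Sr} A. Sourmelidis, An additive application of the resonance method, \emph{Mathematika} \textbf{72} (2026), no.~3, e70106.

\end{thebibliography}
\end{document}
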